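# Breaking the square-root barrier for systems of quadratic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R\ge2$. We prove the Hardy–Littlewood asymptotic formula for every nonsingular system of $R$ quadratic forms in $n\ge 4R$ variables over every number field, uniformly in the values represented. The Hasse principle, weak approximation and the Manin–Peyre conjecture follow for the corresponding complete intersections. This includes two quadrics in eight variables. When $n=4R$, the minor arcs taken in absolute value are as large as the main term. We obtain the necessary cancellation from Ratner's theorem and the Weil representation.

## 1. Introduction

### Previous results

A system of $R$ quadratic equations in $n$ integer variables of size $P$ should have about $P^{n-2R}$ solutions. The exponential sum in the circle method has typical size $P^{n/2}$. An argument that takes absolute values on the minor arcs therefore needs $n\ge4R+1$. This is the square-root barrier.

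For $R=1$, Kloosterman [Kl] passed the barrier and treated four variables. Heath-Brown [HB1] asked for a version of Kloosterman's method for two equations, and Li, Rydin Myerson and Vishe [LRV] constructed one. For general nonsingular systems, the asymptotic formula is known in the following ranges.

| Field | $R$ | Range | Source |
|---|---|---|---|
| $\mathbb Q$; number fields | any | $n\ge2R^2+3R$ | Birch [Bi]; Skinner [Sk] |
| $\mathbb Q$ | any | $n\ge9R$ | Rydin Myerson [RM] |
| $\mathbb Q$; number fields | 2 | $n\ge11$ | Munshi [Mu]; Molla [Mo] |
| $\mathbb Q$ | 2 | $n\ge10$, or $n\ge9$ under generalized Lindelöf | [LRV] |
| $\mathbb Q$ | any | $n\ge4R+1$ | Kim and Yeon [KY] |

The recent theorem of Kim and Yeon reaches the barrier. To my knowledge it has not been passed for nonsingular systems with $R\ge2$, even for general diagonal ones. Browning and Munshi [BM] treated a special family of singular pairs in eight variables. For $R=2$ the Hasse principle, without a count, is known for $n\ge8$ by Heath-Brown [HB2] and for $n=7$ by Wei [We].

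### Notation

Let $k$ be a number field of degree $d$, with ring of integers $\mathcal O$ and different $\mathfrak d$. Put $E=k\otimes\mathbb R=\prod_\nu k_\nu$ and $d_\nu=[k_\nu:\mathbb R]$. The letter $\nu$ always denotes an infinite place. For a vector or tensor $x$ over $E$, let $|x_\nu|$ be its Euclidean norm at $\nu$, and put
$$|x|=\max_\nu|x_\nu|,\qquad H(x)=\prod_\nu|x_\nu|^{d_\nu}.$$
Write $\mathbf e(z)=\exp(2\pi i\operatorname{Tr}_{E/\mathbb R}z)$. We normalize the measures on $E^n$ and on the frequency space $E^R$ so that $\mathcal O^n$ and $(\mathfrak d^{-1})^R$ have covolume one.

Let $F=(F_1,\dots,F_R)$, where $F_i(x)=\frac12x^TM_ix$ and $M_i$ is a symmetric $n\times n$ matrix over $E$. Put $M(\alpha)=\sum\alpha_iM_i$. We call $F$ *nonsingular* if, at each $\nu$, there are no nonzero $z\in\mathbb C^n$ and $\alpha\in\mathbb C^R$ with
$$F(z)=0,\qquad M(\alpha)z=0. \tag{1}$$
For forms over $k$, this says that $F=0$ is a smooth complete intersection in $\mathbb P^{n-1}$.

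**Throughout, $F$ is nonsingular, $R\ge2$ and $n\ge4R$.**

Fix $w\in C_c^\infty(E^n)$ and a function $\psi:\mathcal O^n\to\mathbb C$ that is periodic modulo some positive integer. Let $\mathcal Q$ be the set of $a\in E^R$ for which $M(a)$ has entries in $k$. If $F$ is defined over $k$, then $\mathcal Q=k^R$. For $a\in\mathcal Q$, let $G(a)$ be the mean value of the periodic function $\psi(x)\mathbf e(a\cdot F(x))$ on $\mathcal O^n$. Put
$$J(\xi)=\int_{E^n}w(x)\mathbf e(\xi\cdot F(x))\,dx,\qquad \mathfrak I(y)=\int_{E^R}J(\xi)\mathbf e(-\xi\cdot y)\,d\xi.$$

### New results

**Theorem 1.** *Suppose $F$ has coefficients in $\mathcal O$. The singular integral $\mathfrak I$ and the singular series*
$$\mathfrak S(m)=\sum_{a\in(k/\mathfrak d^{-1})^R}G(a)\mathbf e(-a\cdot m)$$
*converge absolutely. As $P\to\infty$, uniformly in $m\in\mathcal O^R$,*
$$\sum_{x\in\mathcal O^n,\ F(x)=m}\psi(x)w(x/P)=\big(\mathfrak S(m)\,\mathfrak I(m/P^2)+o(1)\big)P^{d(n-2R)}.$$

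**Corollary 2.** *Let $X\subset\mathbb P^{n-1}_k$ be a smooth complete intersection of $R\ge2$ quadrics, with $n\ge4R$. Then $X$ satisfies the Hasse principle and weak approximation. The number of points of $X(k)$ of height at most $T$ is $(c_X+o(1))T^{n-2R}$, where $c_X$ is Peyre's constant.*

Here the height of $[x]$ is $H(x)$ divided by the norm of the ideal generated by the coordinates of $x$.

**Theorem 3.** *Let $k=\mathbb Q$ and let $F$ have real coefficients. Suppose no nontrivial real linear combination of the $F_i$ has rational coefficients. Then, for $w\ge0$ and every bounded box $I\subset\mathbb R^R$,*
$$\sum_{x\in\mathbb Z^n,\ F(x)\in I}w(x/P)=\big(\operatorname{vol}(I)\,\mathfrak I(0)+o(1)\big)P^{n-2R}.$$

The main new case is $n=4R$. For example, we obtain the Manin–Peyre conjecture for two quadrics in $\mathbb P^7$ and the Hasse principle for three quadrics in $\mathbb P^{11}$. Over general number fields the improvement on the table is larger. Theorem 3 is a quantitative Oppenheim theorem for systems; Müller's theorem of this kind [Mü] requires every nonzero form in the real pencil to have rank greater than $8R$.

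The condition $R\ge2$ is necessary, since $x_1x_2=x_3x_4$ has $\asymp P^2\log P$ solutions. Our proof gives no rate of convergence. For $k=\mathbb Q$, $n>4R$ and fixed $m$, Kim and Yeon obtain a power saving.

All three results follow from one statement about the sum
$$S(\alpha)=\sum_{x\in\mathcal O^n}\psi(x)w(x/P)\mathbf e(\alpha\cdot F(x)).$$

**Theorem 4.** *Let $\phi\in C_c(E^R)$. Uniformly for $m\in E^R$ with $|m|\ll P^2$,*
$$P^{-d(n-2R)}\int\phi(\alpha)S(\alpha)\mathbf e(-\alpha\cdot m)\,d\alpha=\mathfrak I(m/P^2)\sum_{a\in\mathcal Q}\phi(a)G(a)\mathbf e(-a\cdot m)+o(1).$$
*The sum over $a$ and the integral defining $\mathfrak I$ converge absolutely.*

### Method

One has $|S(\alpha)|\ll P^{dn/2}h^{1/2}$, where $h$ is the height of a symplectic lattice. Following [EMM1] and [BGHM], Kim and Yeon bound the moments of $h$ of exponent below $2R/n$, with a loss of $P^\varepsilon$. We add two steps.

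First, we show that at the critical exponent $2R/n$ the moment is bounded, and the integrand is uniformly integrable away from the major arcs (§6). The obstruction is a class of *resonant* lattices, analogous to those with quasi-null subspaces in [EMM2]. We show that they are rare using the Bombieri–Pila determinant method [BP] (§5).

Second, we prove cancellation in what remains (§7). The normalized sum is a theta function. We study it through the theorems of Ratner and Shah, as Marklof did for single forms [Ma]. Its limiting mean value is a tempered distribution that is invariant under one copy of $\mathrm{SL}_2$ for each nondegenerate form in the pencil. Nonsingularity forces such a distribution to vanish.

Sections 3 and 4 prove the subcritical estimates in the form we need. They use a local version of the repulsion principle of [BG, Mü, RM], and exponents that vary with the dimension, as in [BQ].

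### Conventions

Put
$$\theta=2R/n\le\tfrac12,\qquad r=n-R+1,\qquad P=e^t,\qquad B=\{\alpha\in E^R:|\alpha|\le1\}.$$
The letter $c$ denotes a small positive constant that may change from line to line. Constants may depend on $k$, $F$ and other fixed data.

We use the Remez inequality [BrG] in the following form. If $f\ne0$ is a polynomial map of bounded degree on a convex body, then $|f|\le\varepsilon\sup|f|$ on a proportion $O(\varepsilon^c)$ of the body.

## 2. Consequences of nonsingularity

In this section and the next we work at one place $\nu$.

**Lemma 2.1.**

(a) *For nonzero $\alpha\in\mathbb C^R$, the rank of $M(\alpha)$ is at least $r$.*

(b) *The function $|\det M(\omega)|^{-d_\nu/2}$ is integrable on the unit sphere of $k_\nu^R$. In particular $\det M\not\equiv0$.*

(c) *Let $\alpha,\alpha'$ be linearly independent, with $M(\alpha)$ invertible, and put $A=M(\alpha)^{-1}M(\alpha')$. If $x\in\mathbb C^n$ and $F(e^{sA}x)=0$ for all real $s$, then $x=0$.*

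*Proof.* (a) The form $\alpha\cdot F$ vanishes on $\ker M(\alpha)$, so $F=0$ imposes at most $R-1$ equations there. A kernel of dimension at least $R$ would contain a nonzero solution of (1).

(b) Let $\sigma_j(\alpha)$ be the singular values of $M(\alpha)$. A complex quadratic form can be diagonalized by a unitary substitution, so for $\varepsilon>0$
$$\int_{\mathbb C^n}\exp\big(2\pi i\operatorname{Re}(\alpha\cdot F(z))-\pi\varepsilon|z|^2\big)\,dz=\prod_{j=1}^n(\varepsilon^2+\sigma_j(\alpha)^2)^{-1/2}.$$
Integrate this against a nonnegative function in $C_c^\infty(\mathbb C^R\setminus\{0\})$. Split the $z$-integral smoothly into a bounded piece and dyadic pieces $|z|\asymp T$.

After rescaling a dyadic piece, the phase is $T^2\operatorname{Re}(\alpha\cdot F(z))$. By nonsingularity it has no critical point in $(\alpha,z)$ on the support. The derivatives of the amplitude are bounded uniformly in $T$ and $\varepsilon$. Repeated integration by parts shows that the piece contributes $O(T^{-1})$. Letting $\varepsilon\to0$, we see that $|\det M|^{-1}$ is locally integrable on $\mathbb C^R\setminus\{0\}$. By homogeneity this proves (b) at a complex place.

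At a real place, take a log resolution of $\det M=0$ in $\mathbb A^R\setminus\{0\}$, defined over $\mathbb R$ [Hi]. Near each real point upstairs there are real coordinates in which $\det M$ and the Jacobian are units times $\prod y_j^{a_j}$ and $\prod y_j^{b_j}$. The complex integrability gives $2b_j-a_j>-2$. This is exactly the condition for $\prod|y_j|^{b_j-a_j/2}$ to be locally integrable over $\mathbb R$. Since the resolution is proper, (b) follows.

(c) The identity extends to complex $s$. If $x\ne0$, write $e^{sA}x=\sum_\lambda e^{\lambda s}x_\lambda(s)$, where each $x_\lambda$ is a nonzero polynomial whose leading coefficient is a $\lambda$-eigenvector of $A$. Let $s\to\infty$ along a ray on which the numbers $\operatorname{Re}(\lambda s)$ are distinct. The line through $e^{sA}x$ tends to an eigenline $\mathbb Cz$. Then $F(z)=0$ and $M(\alpha'-\lambda\alpha)z=0$, contradicting nonsingularity. ∎

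## 3. Estimates for a single subspace

Use the symplectic form $[(x,y),(x',y')]=x\cdot y'-x'\cdot y$, and put
$$g_t(x,y)=(e^{-t}x,e^ty),\qquad u_\alpha(x,y)=(x,y+M(\alpha)x).$$
Then $g_tu_\alpha=u_{e^{2t}\alpha}g_t$. If $M(\alpha)$ is invertible, the matrices
$$\begin{pmatrix}0&0\\M(\alpha)&0\end{pmatrix},\qquad\begin{pmatrix}-I&0\\0&I\end{pmatrix},\qquad\begin{pmatrix}0&M(\alpha)^{-1}\\0&0\end{pmatrix} \tag{2}$$
form an $\mathfrak{sl}_2$-triple. The first two generate $u_{s\alpha}$ and $g_t$.

The $i$-th exterior power is an orthogonal sum of weight spaces on which $g_t$ acts by $e^{lt}$, for $l=-i,2-i,\dots,i$. When $i=n$, the space of weight $-n$ is spanned by $p_0=e_1\wedge\dots\wedge e_n$. Put
$$p(\alpha)=u_\alpha p_0.$$
Up to sign, the coordinates of $p(\alpha)$ are the minors of $M(\alpha)$ of all sizes, including the empty minor $1$. The map $u_\alpha$ preserves the $p_0$-coordinate of every vector.

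Call a nonzero $i$-vector *isotropic* if it is the wedge of a basis of an isotropic subspace. Fix a closed ball $\Omega\subset k_\nu^R$ centred at $0$. Let $v$ be an isotropic unit $i$-vector with $1\le i\le n$, let $t\ge0$, and put
$$f(\alpha)=|g_tu_\alpha v|.$$
Let $\alpha_0$ minimize $f$ on $\Omega$. The following estimates are uniform in $v$ and $t$.

**Lemma 3.1.**

(a) *The set of $\alpha\in\Omega$ with $f(\alpha)\le e^{t/2}$ has measure $O(e^{-ct})$.*

(b) *If $\alpha=\alpha_0+\rho\omega\in\Omega$, with $\rho>0$ and $|\omega|=1$, then $f(\alpha)^2\gg\rho^i|\det M(\omega)|$.*

*Proof.* (a) Let $\mathrm{pr}_+$ be the projection onto the positive weights. We claim that the polynomial $\mathrm{pr}_+(u_\alpha v)$ is not identically zero.

Suppose it is. In a nontrivial irreducible $\mathfrak{sl}_2$-module, some power of the raising operator sends any given nonzero vector to a highest weight vector, which has positive weight. Hence $v$ is killed by every triple (2), and its subspace $L$ is stable under these triples.

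It follows that $L=W\oplus M(\alpha)W$ for a fixed subspace $W\ne0$ and every invertible $M(\alpha)$. Isotropy gives $F|_W=0$. Also $W$ is stable under $M(\alpha)^{-1}M(\alpha')$. This contradicts Lemma 2.1(c) and proves the claim.

By compactness, $\sup_\Omega|\mathrm{pr}_+(u_\alpha v)|\gg1$ uniformly in $v$. Since $f(\alpha)\ge e^t|\mathrm{pr}_+(u_\alpha v)|$, the Remez inequality gives (a).

(b) Let $Q_\alpha$ be the positive semidefinite operator on $L$ that represents the form $|y+M(\alpha)x|^2$. Computing a Gram determinant gives
$$f(\alpha)^2\asymp e^{-2it}\det(I+e^{4t}Q_\alpha).$$
For positive semidefinite operators, $\det(I+Q)\det(I+Q')\ge\det(I+Q+Q')$. Therefore
$$f(\alpha)^4\ge f(\alpha)^2f(\alpha_0)^2\gg\det(Q_\alpha+Q_{\alpha_0}).$$
The form attached to $Q_\alpha+Q_{\alpha_0}$ is $\gg|y+M(\alpha_0)x|^2+\rho^2|M(\omega)x|^2$. Let $\sigma_1\le\dots\le\sigma_n\ll1$ be the singular values of $M(\omega)$. By the min-max principle, the $j$-th smallest eigenvalue of $Q_\alpha+Q_{\alpha_0}$ is $\gg\rho^2\sigma_j^2$. Its determinant is thus $\gg\rho^{2i}|\det M(\omega)|^2$. ∎

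**Lemma 3.2.**

(a) *If $\gamma>\max(1,i/2R)$, then $\int_\Omega f^{-d_\nu/\gamma}\,d\alpha\ll e^{-ct}$.*

(b) *If $i=n$ and $\Delta=e^{nt}f(\alpha_0)$, then $\Delta\gg1$ and $\int_\Omega f^{-\theta d_\nu}\,d\alpha\ll\Delta^{-c}$.*

*Proof.* (a) Choose $\gamma'$ with $\max(1,i/2R)<\gamma'<\gamma$. In polar coordinates about $\alpha_0$, Lemmas 3.1(b) and 2.1(b) give $\int_\Omega f^{-d_\nu/\gamma'}\ll1$. Apply Hölder's inequality on the exceptional set of Lemma 3.1(a), and use $f>e^{t/2}$ elsewhere.

(b) The weights lie between $-n$ and $n$, so $1\ll\Delta\ll e^{2nt}$. For an integer $s\in[0,t]$, substitute $\alpha=\alpha_0+e^{-2s}\beta$ with $\beta\in2\Omega$. Since $n\theta=2R$,
$$f^{-\theta d_\nu}d\alpha=(e^{ns}f)^{-\theta d_\nu}d\beta.$$

Consider the shell $\beta\in2\Omega\setminus2e^{-2}\Omega$, with $\alpha\in\Omega$. By Lemma 3.1(b), the new integrand is $\ll|\det M(\omega)|^{-\theta d_\nu/2}$ there. It is therefore bounded in $L^2$, by Lemma 2.1(b). Moreover
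$$e^{ns}f=|g_{t-s}u_\beta v'|,\qquad v'=e^{ns}g_su_{\alpha_0}v,\qquad|v'|\gg1.$$
By Lemma 3.1(a), the integrand is $O(e^{-c(t-s)})$ outside a set of measure $O(e^{-c(t-s)})$. By Cauchy–Schwarz, the shell contributes $O(e^{-c(t-s)})$.

Sum over the shells with $s<s_0$, and use $f\ge e^{-nt}\Delta$ on the remaining ball. The integral is
$$\ll e^{-c(t-s_0)}+\big(\Delta e^{-n(t-s_0)}\big)^{-\theta d_\nu}.$$
Choose the integer $s_0\in[0,t]$ so that $e^{n(t-s_0)}\asymp\Delta^{1/2}$. ∎

## 4. Lattices and subcritical moments

We now work over $E$, and $\Omega$ denotes any fixed dilate of $B$. This is a product of balls, one at each place. An integral of a power of $H(g_tu_\alpha v)$ over $\Omega$ thus factors into integrals of the kind in Lemma 3.2.

A *lattice* will mean $\Lambda=g\mathcal O^{2n}$ with $g\in\mathrm{Sp}_{2n}(E)$. Let $\lambda_1\le\dots\le\lambda_{2n}$ be its successive minima with respect to linear independence over $k$, attained by independent vectors $b_1,\dots,b_{2n}$. Put
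$$v_i(\Lambda)=b_1\wedge\dots\wedge b_i,\qquad h_i(\Lambda)=(\lambda_1\cdots\lambda_i)^{-d},\qquad h=h_n.$$
We need four facts, all uniform in $\Lambda$.

**(L1)** *We have $\lambda_i\lambda_{2n+1-i}\asymp1$. Hence $h_{n+1}\asymp h_{n-1}$, and for $T\ge1$ there are $O(hT^{2nd})$ vectors of norm at most $T$ in $\Lambda$.*

Indeed, the minima over $\mathbb Z$ are comparable to the $\lambda_i$, each repeated $d$ times. The dual of $\Lambda$ under $\operatorname{Tr}[\ ,\ ]$ is $\mathfrak d^{-1}\Lambda$, so Mahler's transference theorem applies.

**(L2)** *The module $\bigoplus\mathcal Ob_i$ has bounded index in $\Lambda$. At every place $|v_i(\Lambda)_\nu|\asymp\lambda_1\cdots\lambda_i$. The inverse of the matrix $(b_1,\dots,b_{2n})$ has norm $O(1/\lambda_1)$.*

The index is the absolute norm of the determinant of this matrix. It lies between $1$ and $(\prod\lambda_i)^d\ll1$. So Hadamard's inequality is sharp up to a constant at every place. This gives the second assertion, and Cramer's rule gives the third.

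**(L3)** *The vectors of norm less than $1$ in $\Lambda$ span an isotropic subspace.*

Their symplectic products lie in $\mathcal O$ and have all conjugates of modulus less than $1$.

**(L4)** *Let $g\in\mathrm{Sp}_{2n}(E)$. We have $h_i(g\Lambda)\ll H(gv_i(\Lambda))^{-1}$, with constant independent of $g$, in each of the following cases:*

1. *$\lambda_{i+1}/\lambda_i>\|g\|\,\|g^{-1}\|$, in the operator norm;*
2. *$i=n$, and there is a path $g(s)$ from $1$ to $g$ along which $\lambda_n(g(s)\Lambda)<1$.*

In both cases the first $i$ minimal vectors of $g\Lambda$ lie in the $k$-span of $gb_1,\dots,gb_i$. In the first case all other vectors are too long. In the second, the vectors of norm less than $1$ in $g(s)\Lambda$ span an $n$-dimensional space by (L3), and its preimage under $g(s)$ is locally constant. By (L2), $v_i(g\Lambda)$ is therefore $gv_i(\Lambda)$ times a nonzero element of $k$ with bounded denominator. This proves (L4).

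Put $\Lambda_{t,\alpha}=g_tu_\alpha\mathcal O^{2n}$. For $0\le s\le t$ and any function $f\ge0$,
$$\Lambda_{t,\alpha+e^{-2s}\beta}=g_{t-s}u_\beta\Lambda_{s,\alpha},\qquad\int_\Omega f\,d\alpha\ll\int_{\Omega+B}\int_Bf(\alpha+e^{-2s}\beta)\,d\beta\,d\alpha. \tag{3}$$

For $0\le i\le n$ define
$$\gamma_i=\frac1{2\theta}\Big(1+\frac{2i+1}{2n}\Big).$$
Then $\gamma_i>\max(1,i/2R)$. It will be essential that
$$1/\gamma_{n-1}>\theta. \tag{4}$$

**Proposition 4.1.** *For $1\le i\le n$ and $t\ge0$, we have $\int_\Omega h_i(\Lambda_{t,\alpha})^{1/\gamma_i}\,d\alpha\ll1$.*

*Proof.* We choose a large $T$, and then $C_0$ large in terms of $T$. Put
$$\Phi_i=\big(e^{-C_0i(2n-i)}h_i\big)^{1/\gamma_i},\qquad\Phi_0=1,\qquad\Phi=\max_{0\le i\le n}\Phi_i.$$
We claim that, for $1\le i\le n$, the mean of $\Phi_i(g_Tu_\beta\Lambda)$ over $\beta\in B$ is at most $\Phi(\Lambda)/2n$.

We always have $\Phi_i(g_Tu_\beta\Lambda)\le C_T\Phi_i(\Lambda)$, with $C_T$ independent of $C_0$. So we may assume $\Phi_i(\Lambda)\ge\Phi(\Lambda)/(2nC_T)$. Write $s=\log\Phi(\Lambda)\ge0$ and set $\gamma_{n+1}=\gamma_{n-1}$. For $0\le j\le n+1$,
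$$\log h_j(\Lambda)\le\gamma_js+C_0j(2n-j)+O(1),$$
and for $j=i$ equality holds up to $O_T(1)$. The sequence $\gamma_j$ is concave. Therefore
$$d\log(\lambda_{i+1}/\lambda_i)=2\log h_i-\log h_{i-1}-\log h_{i+1}\ge2C_0-O_T(1).$$

For large $C_0$, case 1 of (L4) applies. Since $\lambda_i\lambda_{i+1}\ll1$, we also have $\lambda_i<1$, so $v_i(\Lambda)$ is isotropic. By Lemma 3.2(a) and (L2), the mean in question is at most $Ce^{-cT}\Phi_i(\Lambda)$, with $C$ independent of $T$ and $C_0$. The claim follows if $T$ is large.

Thus the mean of $\Phi(g_Tu_\beta\Lambda)$ is at most $1+\frac12\Phi(\Lambda)$. Iterating, the mean of
$$\Phi\big(\Lambda_{lT,\ \alpha+\beta_1+e^{-2T}\beta_2+\dots+e^{-2(l-1)T}\beta_l}\big)$$
over $\beta_1,\dots,\beta_l\in B$ is at most $2+\Phi(\Lambda_{0,\alpha})$. Integrating over $\alpha\in\Omega+2B$ proves the proposition for $t=lT$. A bounded change in $t$ changes $h_i$ by a bounded factor. ∎

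## 5. Resonant lattices are rare

Call $\Lambda$ *$\eta$-resonant* if there are a wedge $v$ of $n$ vectors of $\Lambda$, a scalar $\kappa\in E^\times$ with $|\kappa|\le1$, and $\beta\in B$, such that
$$|\kappa^{-1}v-p(\beta)|\le\eta.$$

**Proposition 5.1.** *For $t\ge0$ and $0<\eta\le1$, the set of $\alpha\in\Omega$ for which $\Lambda_{t,\alpha}$ is $\eta$-resonant has measure $O(\eta^c+e^{-ct})$.*

*Proof.* **Step 1: choice of degrees.** At each place, the $r\times r$ minors of $M(\xi)$ have no common nonzero complex zero, by Lemma 2.1(a). Their ideal thus contains every form of degree at least some $l_0$. By induction, any polynomial of degree at most $l$ is a linear combination of products of at most $l/r$ such minors with a monomial of degree less than $l_0$.

The minors, the variables $\xi_j$ and the constant $1$ are all linear functions of $p(\xi)$. Hence every polynomial of degree at most $l$ is a linear function of $p(\xi)^{\otimes D}$, where $D=\lceil l/r\rceil+l_0$.

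Since $n\ge4R$ and $R\ge2$,
$$\frac nr\cdot\frac{R+1}R\le\frac{4(R+1)}{3R+1}\le\frac{12}7.$$
As $\frac{21}{20}\cdot\frac{12}7<\frac{19}{10}$, we can fix $l$ so large that
$$\frac{21}{20}\,nD<\frac{19}{10}\cdot\frac{Rl}{R+1}. \tag{5}$$
Let $N=\binom{l+R}R$ be the number of monomials of degree at most $l$. The sum of their degrees is $RlN/(R+1)$.

**Step 2: a determinant argument.** Let $C_1$ be a large constant. Suppose $s\ge0$, $\eta\le e^{-C_1s}$ and $\lambda_1(\Lambda)\ge e^{-s/20}$. We claim that
$$\operatorname{meas}\{\alpha\in B:\ g_su_\alpha\Lambda\text{ is }\eta\text{-resonant}\}\ll e^{-cs}. \tag{6}$$
We may assume $s$ is large. Put $\rho=e^{-19s/10}$, and cover $B$ with bounded overlap by translates $B'$ of $\rho B$. Fix one such $B'$.

Let $\alpha\in B'$ belong to the set in (6). Applying $(g_su_\alpha)^{-1}$ to the definition of resonance gives a wedge $v$ of $n$ vectors of $\Lambda$ with
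$$v=\kappa e^{ns}z,\qquad z=p(\xi)+O(\eta),\qquad\xi=-\alpha+e^{-2s}\beta. \tag{7}$$
Take any $N$ vectors $v^{(1)},\dots,v^{(N)}$ that arise in this way, and put
$$V=(v^{(1)})^{\otimes D}\wedge\dots\wedge(v^{(N)})^{\otimes D}.$$

Expand $p(\xi)^{\otimes D}$ about the centre of $-B'$, which is within $2\rho$ of each $\xi$. In the wedge product, only terms involving $N$ distinct monomials survive. Hence
$$|V|\ll e^{nDNs}\big(\rho^{RlN/(R+1)}+\eta\big).$$

On the other hand, $V$ may be viewed as an integral combination of tensor products of $nDN$ vectors of $\Lambda$. Its coordinates in the basis built from the $b_i$ lie in $k$ and have bounded denominators. If $V\ne0$, then (L2) gives
$$|V|\gg\lambda_1^{nDN}\ge e^{-nDNs/20}.$$
By (5), these two bounds are incompatible when $C_1$ and $s$ are large. So $V=0$.

Fix a place $\nu$. We have shown that all the vectors $z_\nu^{\otimes D}$ from (7) together span a space of dimension less than $N$. By Step 1, there is a fixed linear map $f\mapsto\ell_f$, from polynomials of degree at most $l$ to linear functionals, with $\ell_f(p(\xi)^{\otimes D})=f(\xi)$. Its domain has dimension $N$. So there is a polynomial $f$, with coefficient norm one, such that $\ell_f$ kills every $z_\nu^{\otimes D}$. Then $|f(\xi_\nu)|\ll\eta$ for every $\xi$ in (7).

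Let $\Sigma=\sup_{\alpha\in B'}|f(-\alpha_\nu)|$. Equivalence of norms on polynomials gives $\Sigma\gg\rho^l$, and $|\nabla f|\ll\Sigma/\rho$ on the ball of twice the radius. Each $\alpha\in B'$ in the set (6) therefore satisfies
$$|f(-\alpha_\nu)|\ll\big(\eta\rho^{-l}+e^{-2s}\rho^{-1}\big)\Sigma\ll e^{-s/10}\Sigma.$$
By the Remez inequality, these $\alpha$ form a proportion $O(e^{-cs})$ of $B'$. Summing over $B'$ proves (6).

**Step 3.** Take $s=\min(t,\ C_1^{-1}\log(1/\eta))$. By Proposition 4.1 with $i=1$, the set of $\alpha\in\Omega+B$ with $\lambda_1(\Lambda_{t-s,\alpha})<e^{-s/20}$ has measure $O(e^{-cs})$. For all other $\alpha$, apply (6) to $\Lambda_{t-s,\alpha}$. The result follows from (3), with $t-s$ in place of $s$. ∎

## 6. The critical moment

Fix $c_0>0$ so small that $c_0\|u_\beta\|\le\frac12$ for $\beta\in B$, and $\lambda_1(\Lambda_{0,\alpha})>c_0$ for $\alpha\in\Omega$. Given $t\ge0$ and $\alpha\in\Omega$, let $\tau=\tau(\alpha)$ be the least positive integer such that
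$$\lambda_n(\Lambda_{s,\alpha})\le c_0\quad\text{for all real }s\text{ with }\tau\le s\le t.$$
The condition is vacuous when $\tau>t$. By minimality and the choice of $c_0$,
$$\lambda_n(\Lambda_{s,\alpha})>c_0\quad\text{for some }s\in[\tau-1,\tau)\text{ with }s\le t. \tag{8}$$

**Lemma 6.1.** *For integers $1\le j\le t$,*
$$\int_{\tau(\alpha)=j}h(\Lambda_{t,\alpha})^\theta\,d\alpha\ll e^{-c\min(j,\,t-j)}.$$

*Proof.* Put $T=t-j$. By (3), the integral is
$$\ll\int_{\Omega+B}\int_{B_\alpha}h(g_Tu_\beta\Lambda_{j,\alpha})^\theta\,d\beta\,d\alpha,$$
where $B_\alpha$ is the set of $\beta\in B$ such that $\alpha+e^{-2j}\beta$ lies in $\Omega$ and has $\tau=j$. Fix $\alpha$ with $B_\alpha\ne\emptyset$, and write $\Lambda=\Lambda_{j,\alpha}$ and $v=v_n(\Lambda)$.

For $\beta\in B_\alpha$, (8) gives $c_0/e\le\lambda_n(u_\beta\Lambda)\le c_0$. Hence $\lambda_n(\Lambda)\asymp1$, and so
$$H(v)^{-1}\asymp h(\Lambda)\asymp h_{n-1}(\Lambda).$$
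We have $\lambda_n\le\frac12$ along the path $u_{s\beta}\Lambda$ for $0\le s\le1$, and then along $g_su_\beta\Lambda$ for $0\le s\le T$. Thus $v$ is isotropic, $|v|\le1$, and case 2 of (L4) applies. By Lemma 3.2(b), the inner integral is
$$\ll\int_BH(g_Tu_\beta v)^{-\theta}\,d\beta\ll h_{n-1}(\Lambda)^\theta\prod_\nu\Delta_\nu^{-c},$$
where
$$\Delta_\nu=e^{nT}\min_{\beta\in B}\frac{|(g_Tu_\beta v)_\nu|}{|v_\nu|}\gg1.$$
The product is $O(e^{-cT})$ unless $T$ is large and $\Delta_\nu\le e^T$ for all $\nu$.

In the latter case, choose $\beta\in B$ attaining the minimum at every place. Let $\kappa$ be the $p_0$-coordinate of $v$. All other coordinates have weight at least $2-n$, so
$$|(u_\beta v-\kappa p_0)_\nu|\le e^{-T}|v_\nu|.$$
Hence $|v_\nu|\ll|\kappa_\nu|\le1$ and $\kappa^{-1}v=p(-\beta)+O(e^{-T})$. So $\Lambda$ is $e^{-T/2}$-resonant.

Our integral is therefore
$$\ll\int_{\Omega+B}h_{n-1}(\Lambda_{j,\alpha})^\theta\Big(e^{-cT}+\mathbf 1\big[\Lambda_{j,\alpha}\text{ is }e^{-T/2}\text{-resonant}\big]\Big)\,d\alpha.$$
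By (4) and Proposition 4.1, the function $h_{n-1}^\theta$ is bounded in $L^{1+c}$. Hölder's inequality and Proposition 5.1 give the bound $O(e^{-cT}+e^{-cj})$. ∎

Let $\mathcal Q_K$ be the set of $a\in\mathcal Q\cap\Omega$ such that $qM(a)$ has entries in $\mathcal O$ for some positive integer $q\le K$. It is finite, because $M$ is injective. Define the major arcs by
$$\mathfrak M_K=\bigcup_{a\in\mathcal Q_K}(a+Ke^{-2t}B).$$

**Proposition 6.2.** *Write $h=h(\Lambda_{t,\alpha})$. Then*

(a) $\displaystyle\sup_{t\ge0}\int_\Omega h^\theta\,d\alpha<\infty$;

(b) $\displaystyle\lim_{K\to\infty}\limsup_{t\to\infty}\int_{\Omega\setminus\mathfrak M_K}h^\theta\,\mathbf 1[h>K]\,d\alpha=0$.

*Proof.* Fix an integer $j_0\ge0$. If $\tau>t-j_0$, then (8) gives $\lambda_n(\Lambda_{t,\alpha})\ge c_0e^{-j_0-1}$, so $h\ll_{j_0}h_{n-1}$. Taking $j_0=0$, part (a) follows from Lemma 6.1, Proposition 4.1 and (4).

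In (b), the range $\tau>t-j_0$ contributes $O_{j_0}(K^{-c})$, again by Proposition 4.1 and (4). The range $j_0<\tau\le t-j_0$ contributes $O(e^{-cj_0})$, by Lemma 6.1. Since $j_0$ is arbitrary, it remains to treat $\tau\le j_0$ for fixed $j_0$.

For such $\alpha$ and $t\ge j_0$, (L4) gives
$$h\ll H(g_tu_\alpha v)^{-1},\qquad v=(g_{j_0}u_\alpha)^{-1}v_n(\Lambda_{j_0,\alpha}).$$
Here $v$ is an isotropic $n$-vector with coordinates in $\mathcal O$ and norm $O_{j_0}(1)$. It lies in a finite set independent of $t$ and $\alpha$. Fix one such $v$.

Suppose that at some place $\nu$ there is no $a\in\Omega$ with $(u_av)_\nu\in k_\nu p_0$. By compactness, $e^{nt}\min_\Omega|(g_tu_\alpha v)_\nu|\gg_v e^{2t}$. Lemma 3.2(b) then shows that $\int_\Omega H(g_tu_\alpha v)^{-\theta}d\alpha\to0$.

Otherwise $v=\kappa p(-a)$ for some $a\in\Omega$. Comparing coordinates shows that $\kappa\in\mathcal O\setminus\{0\}$ and that $M(a)$ has entries in $k$. So $a\in\mathcal Q_K$ for large $K$. As $g_tu_\alpha v=\kappa e^{-nt}p(e^{2t}(\alpha-a))$, we get
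$$\int_{\Omega\setminus\mathfrak M_K}H(g_tu_\alpha v)^{-\theta}\,d\alpha\le\int_{|\xi|>K}H(p(\xi))^{-\theta}\,d\xi.$$
By Lemma 2.1(a), $|p(\xi)_\nu|\gg(1+|\xi_\nu|)^r$. Since $r\theta>R$, the right side tends to $0$ as $K\to\infty$. ∎

## 7. Cancellation

**Lemma 7.1.** *There is a continuous norm $\|\cdot\|_*$ on the Schwartz space such that, for all Schwartz functions $w$, all $t\ge0$ and all $\alpha$,*
$$|S(\alpha)|\le\|w\|_*\,P^{dn/2}\,h(\Lambda_{t,\alpha})^{1/2}.$$

*Proof.* Expand $|S(\alpha)|^2$ as a sum over $x+z$ and $x$. Apply Poisson summation in $x$ on each residue class modulo the period of $\psi$. The function $\int w(x+z)\overline{w(x)}\mathbf e(x\cdot y)\,dx$ is a Schwartz function of $(z,y)$, with seminorms controlled by those of $w$. So, for a fixed positive integer $q$,
$$|S(\alpha)|^2\ll\|w\|_*^2P^{dn}\sum_{z,y\in q^{-1}\mathcal O^n}\big(1+|z|/P+P|y+M(\alpha)z|\big)^{-2nd-1}.$$
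By (L1), the sum is $O(h(\Lambda_{t,\alpha}))$. ∎

For the rest of this section let $n=4R$, so that $\theta=\frac12$.

### The theta function

We recall standard facts about the Weil representation [LV]. Let $\mathbf G$ be the metaplectic group of the real symplectic space $(E^{2n},\operatorname{Tr}[\ ,\ ])$. A $\mathbb Z$-basis of $\mathcal O^n$ and its dual basis identify $\mathbf G$ with the double cover of $\mathrm{Sp}_{2dn}(\mathbb R)$. One-parameter subgroups lift canonically to $\mathbf G$.

The group $\mathbf G$ acts continuously on Schwartz functions and on tempered distributions on $E^n$. The element $u_\alpha$ acts as multiplication by $\mathbf e(\alpha\cdot F(x))$. The subgroup $\operatorname{diag}(e^{-sA},e^{sA^T})$ acts by
$$f(x)\mapsto|{\det}_{\mathbb R}\,e^{sA}|^{1/2}f(e^{sA}x). \tag{9}$$
Taking $A=I$ gives the action of $g_s$.

By the theta transformation law, the distribution $\Xi=\sum_{x\in\mathcal O^n}\psi(x)\delta_x$ is fixed by a finite-index subgroup $\Gamma$ of the inverse image of $\mathrm{Sp}_{2dn}(\mathbb Z)$. We may assume that $\Gamma$ preserves $\mathcal O^{2n}$. Put
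$$Y=\mathbf G/\Gamma,\qquad y_{t,\alpha}=g_tu_\alpha\Gamma,\qquad\Theta_w(g\Gamma)=(g\cdot\Xi)(w).$$
Then $Y$ has finite volume, $\Theta_w$ is continuous, and
$$\Theta_w(y_{t,\alpha})=P^{-dn/2}S(\alpha)=P^{-d(n-2R)}S(\alpha). \tag{10}$$

Let $\tilde h(g\Gamma)$ be the product of $\max(1,\lambda^{-1})$ over the successive minima $\lambda$ of the $\mathbb Z$-lattice $g\mathcal O^{2n}$. This function is continuous, and it is proper by Mahler's criterion. By (L1), $\tilde h(y_{t,\alpha})\asymp h(\Lambda_{t,\alpha})$.

### The limit measure

If $M(\alpha)$ is invertible over $E$, let $\mathbf S_\alpha\subset\mathbf G$ be the connected subgroup whose Lie algebra is the real span of (2). It is locally isomorphic to $\mathrm{SL}_2(\mathbb R)$ and has finite centre. We use the following combination of Ratner's orbit closure theorem [Ra] and Shah's theorem [Sh, Theorem 1.4].

> For every $y\in Y$, the closure of $\mathbf S_\alpha y$ is the orbit of a closed subgroup containing $\mathbf S_\alpha$, and carries a probability measure $\mu_y$ invariant under that subgroup. For every bounded interval $I$ and every $f\in C_c(Y)$,
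> $$\lim_{t\to\infty}\int_If(g_tu_{s\alpha}y)\,ds=|I|\int f\,d\mu_y.$$

**Lemma 7.2.** *There is a finite measure $\mu$ on $Y$, invariant under every $\mathbf S_\alpha$, such that $\int_\Omega f(y_{t,\beta})\,d\beta\to\int f\,d\mu$ for all $f\in C_c(Y)$.*

*Proof.* Fix $\alpha$ and slice $\Omega$ into segments parallel to $\mathbb R\alpha$. Apply the quoted theorem on each segment, and then dominated convergence. The limit exists and is an integral of $\mathbf S_\alpha$-invariant measures. It does not depend on the choice of $\alpha$. ∎

In particular, $\mu$ is invariant under the group $U=\{u_\beta:\beta\in E^R\}$.

**Lemma 7.3.** *We have $\Theta_w\in L^1(\mu)$. If $\varphi\in L^\infty(\mu)$ is an eigenfunction of $U$, then $\int\Theta_w\bar\varphi\,d\mu=0$.*

*Proof.* By Lemma 7.1 and continuity, $|\Theta_w|\ll\|w\|_*\tilde h^{1/2}$ on the support of $\mu$. By Proposition 6.2(a), $\int\tilde h^{1/2}d\mu<\infty$. Thus $\Theta_w$ is integrable, and
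$$\mathcal D(w)=\int\Theta_w\bar\varphi\,d\mu$$
defines a tempered distribution on $E^n$.

Fix $\alpha$ with $M(\alpha)$ invertible. The component of $\varphi$ orthogonal to the $\mathbf S_\alpha$-invariant vectors in $L^2(\mu)$ is an eigenvector of $u_{s\alpha}$. Its matrix coefficient along this subgroup has constant modulus, and tends to zero by the Howe–Moore theorem [HM]. So this component vanishes, and $\varphi$ is $\mathbf S_\alpha$-invariant. By Lemma 7.2, $\mathcal D$ is then invariant under every $\mathbf S_\alpha$.

In particular $\mathbf e(\beta\cdot F)\mathcal D=\mathcal D$ for all $\beta$. Hence $\mathcal D$ is supported on $\{F=0\}$.

Choose $\alpha,\alpha'$ linearly independent at every place, with $M(\alpha)$ and $M(\alpha')$ invertible. Put $A=M(\alpha)^{-1}M(\alpha')$. The stabilizer of $\mathcal D$ is a closed subgroup of $\mathbf G$, and its Lie algebra contains
$$\left[\begin{pmatrix}0&0\\M(\alpha')&0\end{pmatrix},\begin{pmatrix}0&M(\alpha)^{-1}\\0&0\end{pmatrix}\right]=\begin{pmatrix}-A&0\\0&A^T\end{pmatrix}.$$
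By (9), the support of $\mathcal D$ is invariant under $e^{sA}$. Lemma 2.1(c), applied at each place, shows that the support is contained in $\{0\}$.

Thus $\mathcal D$ is a finite combination of derivatives of $\delta_0$. The element $g_t$ multiplies a derivative of order $l$ by $e^{-(dn/2+l)t}$. Since $\mathcal D$ is $g_t$-invariant, $\mathcal D=0$. ∎

For $\zeta\in E^R$ and $L\ge1$ define
$$\mathcal A_Lf(y)=\frac1{\operatorname{meas}(LB)}\int_{LB}f(u_\beta y)\,\mathbf e(-\beta\cdot\zeta)\,d\beta.$$
These operators are contractions on $L^1(\mu)$.

**Lemma 7.4.** *For each $\zeta$, we have $\|\mathcal A_L\Theta_w\|_{L^1(\mu)}\to0$ as $L\to\infty$.*

*Proof.* By the mean ergodic theorem and the density of $L^2$ in $L^1$, the functions $\mathcal A_L\Theta_w$ converge in $L^1$ to some $\Theta^*$ with $\Theta^*(u_\beta y)=\mathbf e(\beta\cdot\zeta)\Theta^*(y)$. Let $\varphi=\Theta^*/|\Theta^*|$, with $\varphi=0$ where $\Theta^*=0$. This is a bounded eigenfunction with the same eigenvalue. Therefore, by Lemma 7.3,
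$$\|\Theta^*\|_1=\lim_{L\to\infty}\int(\mathcal A_L\Theta_w)\bar\varphi\,d\mu=\int\Theta_w\bar\varphi\,d\mu=0.\qquad∎$$

**Remark.** This cancellation cannot be avoided. Take $\psi=1$ and $w\ge0$, $w\ne0$. The proof of Lemma 7.2 shows that the support of $\mu$ contains $y_{t,\alpha}$ for almost all $\alpha\in\Omega$, and hence for all $\alpha\in\Omega$. Since $S(0)\ne0$ for large $P$, we have $\int|\Theta_w|\,d\mu>0$. Consequently $\int_{\Omega\setminus\mathfrak M}|S|\gg P^{d(n-2R)}$ for any choice of major arcs $\mathfrak M$ whose measure tends to zero.

## 8. Proofs of the main results

### Proof of Theorem 4

Choose $\Omega$ containing the support of $\phi$. For bounded $\alpha$ we have $\lambda_1(\Lambda_{t,\alpha})\gg P^{-1}$, so $h\ll P^{dn}$. Lemma 7.1 gives
$$P^{-d(n-2R)}|S(\alpha)|\ll(h/P^{dn})^{1/2-\theta}\,h^\theta\ll h^\theta. \tag{11}$$

**Major arcs.** Fix $K$. For large $P$ the arcs making up $\mathfrak M_K$ are disjoint. Riemann sums on residue classes show that
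$$P^{-dn}S(a+P^{-2}\xi)\to G(a)J(\xi), \tag{12}$$
uniformly for $a\in\mathcal Q_K$ and $|\xi|\le K$. So the normalized contribution of $\mathfrak M_K$ is
$$\sum_{a\in\mathcal Q_K}\phi(a)G(a)\mathbf e(-a\cdot m)\int_{|\xi|\le K}J(\xi)\,\mathbf e(-\xi\cdot m/P^2)\,d\xi+o(1), \tag{13}$$
uniformly in $m$.

By (11), (12) and Proposition 6.2(a) for $\Omega+B$,
$$\sum_{a\in\mathcal Q_K}|G(a)|\int_{|\xi|\le K}|J(\xi)|\,d\xi\ll_{w,\psi}1$$
uniformly in $K$. Taking $\psi=1$, for which $G(0)=1$, shows that $J\in L^1$ for every $w$. Taking $w$ with $J(0)\ne0$ shows that $\sum_{a\in\mathcal Q\cap\Omega}|G(a)|<\infty$ for every $\psi$. Hence, as $K\to\infty$, the main term in (13) tends uniformly to the one in the theorem.

It remains to show that the normalized integral over $\Omega\setminus\mathfrak M_K$ tends to zero when first $P\to\infty$ and then $K\to\infty$.

**Minor arcs, $n>4R$.** Here $\theta<\frac12$. By (11), the integrand tends uniformly to zero where $h\le K$. Proposition 6.2(b) handles the rest.

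**Minor arcs, $n=4R$.** By compactness, it suffices to prove the theorem along sequences with $m/P^2\to\zeta$ for some $\zeta\in E^R$.

Choose $\chi_K\in C_c(Y)$ with $0\le\chi_K\le1$ and $\chi_K=1$ on $\{\tilde h\le CK\}$. Here $C$ is large enough that $\chi_K(y_{t,\alpha})=1$ whenever $h\le K$. Put $\Psi=\chi_K\Theta_w$. By (10), (11) and Proposition 6.2(b), we may replace $\Theta_w$ by $\Psi$ on the minor arcs. Since $\Psi$ is bounded and $\operatorname{meas}(\mathfrak M_K)\to0$, we may then extend the integral to all $\alpha$. We must therefore bound
$$\mathcal I=\int\phi(\alpha)\Psi(y_{t,\alpha})\mathbf e(-\alpha\cdot m)\,d\alpha.$$

Replace $\alpha$ by $\alpha+P^{-2}\beta$ and average over $\beta\in LB$, with $L$ fixed. We have $y_{t,\alpha+P^{-2}\beta}=u_\beta y_{t,\alpha}$, and $\phi$ is uniformly continuous. Hence
$$\mathcal I=\int\phi(\alpha)\,(\mathcal A_L\Psi)(y_{t,\alpha})\,\mathbf e(-\alpha\cdot m)\,d\alpha+o(1).$$
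The function $|\mathcal A_L\Psi|$ lies in $C_c(Y)$. By Lemma 7.2,
$$\limsup_{P\to\infty}|\mathcal I|\le\|\phi\|_\infty\|\mathcal A_L\Psi\|_{L^1(\mu)}\le\|\phi\|_\infty\Big(\|\mathcal A_L\Theta_w\|_{L^1(\mu)}+\|(1-\chi_K)\Theta_w\|_{L^1(\mu)}\Big).$$
The first term tends to zero as $L\to\infty$, by Lemma 7.4. The second tends to zero as $K\to\infty$, by dominated convergence. ∎

### Proof of Theorem 1

Apply Theorem 4 with a function $\phi$ whose translates by $(\mathfrak d^{-1})^R$ sum to $1$, and use orthogonality. This proves the formula for $|m|\ll P^2$.

Since $J\in L^1$, the function $\mathfrak I$ is the continuous density of the image of $w\,dx$ under $F$. So both the count and the main term vanish when $|m|/P^2$ exceeds a constant. ∎

### Proof of Corollary 2

We may take $F$ to have coefficients in $\mathcal O$. The positive functional $w\mapsto\mathfrak I(0)$ is a Radon measure $\sigma$ on $\{F=0\}\subset E^n$. It is homogeneous of degree $d_\nu(n-2R)>0$ in each $x_\nu$, so it gives no mass to the sets $\{x_\nu=0\}$. Elsewhere $F$ is a submersion along $\{F=0\}$, and $\sigma$ is the usual positive Leray measure.

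If $\psi$ is the indicator function of a residue class, absolute convergence and the Chinese remainder theorem give $\mathfrak S(0)=\prod_{\mathfrak p}\sigma_{\mathfrak p}$. This is an absolutely convergent product of the usual local densities. By Hensel's lemma, $\sigma_{\mathfrak p}>0$ if the class contains a nonzero $\mathfrak p$-adic zero of $F$.

Suppose $X$ has points over every completion, and prescribe local points at a finite set of places containing the infinite ones. Lift them to nonzero vectors, integral at the finite places. Choose $w\ge0$ and $\psi$ concentrated near these vectors. Then $\mathfrak S(0)\mathfrak I(0)>0$, and Theorem 1 supplies rational points close to the prescribed ones. This proves the Hasse principle and weak approximation.

For the count, let $\mathfrak S$ be the value of $\mathfrak S(0)$ for $\psi=1$. Restricting $x$ to $\mathfrak a^n$, for a nonzero ideal $\mathfrak a$, multiplies it by $(N\mathfrak a)^{-(n-2R)}$, by homogeneity of the local densities.

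Let $\mathcal F$ be Schanuel's fundamental domain [Sc] for the action of a system of fundamental units on $\{0<H(x)\le1\}$. It is bounded, and is defined by linear inequalities in the $\log|x_\nu|$. Its boundary is $\sigma$-null, by the homogeneity of $\sigma$. Approximating its indicator function from above and below, we obtain
$$\#\{x\in\mathfrak a^n\cap P\mathcal F:F(x)=0\}=\big(\mathfrak S\,\sigma(\mathcal F)+o_{\mathfrak a}(1)\big)(P^d/N\mathfrak a)^{n-2R}.$$

The left side is also $O((P^d/N\mathfrak a)^{n-2R})$ uniformly in $\mathfrak a$. Indeed, Minkowski's theorem gives a nonzero $\gamma\in\mathfrak a^{-1}$ with $|\gamma|\ll(N\mathfrak a)^{-1/d}$, and multiplication by $\gamma$ reduces the bound to the case $\mathfrak a=\mathcal O$.

We can therefore apply Möbius inversion to the ideal generated by the coordinates of $x$, and pass to the limit by dominated convergence. Summing over ideal classes gives the asymptotic formula, with
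$$c_X=\frac{h_k}{w_k}\cdot\frac{\sigma(\mathcal F)\prod_{\mathfrak p}\sigma_{\mathfrak p}}{\zeta_k(n-2R)}.$$
Here $h_k$ is the class number and $w_k$ is the number of roots of unity in $k$. This is the circle-method constant, which agrees with Peyre's constant for smooth Fano complete intersections of dimension at least three; see [Pe, §5] and [Lo]. ∎

### Proof of Theorem 3

Here $\mathcal Q=\{0\}$. Let $f\in L^1(\mathbb R^R)$ be continuous with compactly supported Fourier transform $\phi$. Theorem 4 with $m=0$ gives
$$\sum_xw(x/P)f(F(x))=\Big(\mathfrak I(0)\int f+o(1)\Big)P^{n-2R}.$$

Write $I=\prod I_j$. Take Beurling–Selberg functions $f_j^-\le\mathbf 1_{I_j}\le f_j^+$, which have compactly supported Fourier transforms and satisfy $\int(f_j^+-f_j^-)\le\varepsilon$. Then
$$\prod_jf_j^+-\sum_j(f_j^+-f_j^-)\prod_{l\ne j}f_l^+\ \le\ \mathbf 1_I\ \le\ \prod_jf_j^+.$$
Both outer functions are admissible choices of $f$, and both have integral $\operatorname{vol}(I)+O(\varepsilon)$. Let $P\to\infty$ and then $\varepsilon\to0$. ∎
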